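\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\poly}{poly}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On the Power of Tree-Like Cutting Plane Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

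\begin{abstract}
We study cutting plane (CP) refutations that are tree-like, meaning that no
derived inequality is used twice.

Tseitin formulas were long conjectured to be exponentially hard for CP. Dadush
and Tiwari (CCC 2020) found refutations of quasi-polynomial size, but these
reuse inequalities heavily, and they leave the conjecture standing for tree-like
CP. We disprove it there as well. Tseitin formulas, and all other unsatisfiable
systems of sparse equations modulo $2$, have tree-like CP refutations of
quasi-polynomial size. Our refutations are even \emph{input} refutations: they
keep a single inequality, to which they add axioms and apply division.

This follows from our second result. An enumerative branching proof with $N$
nodes can be serialized into at most $2N-1$ Chv\'atal-Gomory cuts, each obtained
from the original constraints and the \emph{one} preceding cut. We lift cuts
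from faces as Dadush and Tiwari do, and choose the lifting multipliers by an
iterated Diophantine rounding that removes all reuse.

Lastly, we show that a branching (stabbing planes) refutation of depth $D$ in
$n$ variables, with arbitrary coefficients, yields an input refutation of size
$n^{O(D)}$. Together with a known converse, this shows that branching depth
determines the logarithm of tree-like CP size up to a factor $O(\log n)$.
\end{abstract}

\section{Introduction}

A solver that proves infeasibility with cutting planes has to decide which of
its cuts to keep. The most frugal policy uses each derived inequality once and
then forgets it. In proof complexity this policy corresponds to tree-like
proofs, and the basic question is which instances remain easy under it.

We ask this question for propositional formulas, viewed as integer programs. A
CNF formula $\Phi$ in $n$ variables defines the polytope $P_\Phi$ of all
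$\vx \in [0,1]^n$ satisfying
\[
\sum_{x_i \in C} x_i + \sum_{\bar x_i \in C} (1-x_i) - 1 \geq 0
\qquad \text{for every clause } C \text{ of } \Phi .
\]
Refuting $\Phi$ amounts to proving that $P_\Phi$ contains no integer point.

\subsection{Cutting Planes}

Call $u(\vx) = \va\vx + b$ an \emph{integer function} if $\va \in \Z^n$ and
$b \in \Z$. The lines of a CP proof are inequalities $u \geq 0$ with $u$ an
integer function. The axioms are the inequalities defining the polytope,
including the bounds $x_i \geq 0$ and $1-x_i \geq 0$. There are two rules, for
integers $\alpha,\beta \geq 0$ and $c \geq 1$:
\[
\frac{u \geq 0 \qquad u' \geq 0}{\alpha u + \beta u' \geq 0}
\quad\text{(addition)}, \qquad\qquad
\frac{c\,\va\vx + b \geq 0}{\va\vx + \floor{b/c} \geq 0}
\quad\text{(division)}.
\]
Additions followed by one division produce a Chv\'atal-Gomory (CG)
cut~\cite{Chv73}. A \emph{refutation} ends with $-1 \geq 0$. Its \emph{length}
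is the number of lines and its \emph{size} is the total number of bits. Its
\emph{line space} is the number of lines that must be held in memory at once.

A refutation is \emph{tree-like} if each derived line is a premise at most once;
axioms may be repeated. It is an \emph{input} refutation if the only premise of
an inference that need not be an axiom is the most recently derived line. Input
refutations are tree-like and have line space at most $3$. The analogous
restriction of resolution is not even complete.

\subsection{Branching Proofs}

Let $K \subseteq \R^n$ be compact and convex. A \emph{branching proof} for $K$
is a binary tree whose root has region $K$. Each internal node carries an
integer function $\varphi$, and its children intersect its region with
$\set{\varphi \leq 0}$ and with $\set{\varphi \geq 1}$. All leaves must have
empty regions. For $K = P_\Phi$ these are the stabbing planes refutations of
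Beame et al.~\cite{BFI18}.

Dadush and Tiwari~\cite{DT20} singled out the \emph{enumerative} branching
proofs. Here a node $v$ with region $K_v$ is either a leaf with
$K_v = \emptyset$, or it carries $\va \in \Z^n$ and bounds $l \leq u$ with
$\va\vx \in [l,u]$ on $K_v$. In the second case it has one child, with region
$K_v \cap \set{\va\vx = b}$, for every integer $b \in [l,u]$. We write $|\CT|$
for the number of nodes of such a proof $\CT$.

\subsection{Complexity of Tree-Like Cutting Planes}

Lower bounds for tree-like CP go back to Impagliazzo, Pitassi and
Urquhart~\cite{IPU94}, who turned short proofs into efficient communication
protocols. Protocols also show that reuse of lines can save an exponential
factor~\cite{BEGJ00}.

The standard test case has resisted this method. A Tseitin formula has a
variable for each edge of a graph, and it prescribes the parity of the sum of
the variables at each vertex, in such a way that the prescribed parities have
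odd total. On bounded degree expanders these formulas require exponential size
in resolution~\cite{Urq87} and in tree-like Lov\'asz-Schrijver
systems~\cite{IK06}, and they have linear CG rank~\cite{BGH06}. After
composition with a constant size gadget they also become hard for tree-like
CP~\cite{GP18}. The formulas themselves were conjectured to be exponentially
hard for CP; see~\cite{BFI18,DT20} for the history.

Beame et al.\ gave them branching proofs of depth $O(\log^2 n)$. Dadush and
Tiwari noticed that these proofs are enumerative. Building on Cook, Coullard and
Tur\'an~\cite{CCT87}, they serialized every enumerative proof $\CT$ into at most
$2|\CT|-1$ CG cuts, which disproved the conjecture for unrestricted CP. Fleming
et al.~\cite{FGI21} extended the upper bound to linear equations over finite
fields, and to all short branching proofs with small coefficients. A recent
account of these simulations appears in~\cite{BN26}.

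The resulting CP proofs are far from tree-like. They push a hyperplane through
the polytope one unit at a time, and each push invokes the previous bound many
times. Unfolding them into trees therefore costs a factor exponential in the
number of pushes. This leaves the weakest form of the conjecture:
\begin{quote}
\emph{Do Tseitin formulas require tree-like CP refutations of exponential size?}
\end{quote}
To our knowledge, neither a subexponential upper bound nor an exponential lower
bound was known on expanders.

\subsection{Our Contributions}

We answer the question in the negative, and we describe which formulas have
tree-like refutations of quasi-polynomial size.

\subparagraph*{Upper Bounds for Tseitin Formulas}
An equation modulo $2$ is encoded by one clause for each assignment of its
variables that violates it.

\begin{theorem}
\label{thm:tseitin}
Let $\Phi$ encode an unsatisfiable system of $m \geq 2$ linear equations modulo
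$2$, each with at most $k$ variables. Then $\Phi$ has an input CP refutation of
size $2^k(km)^{O(\log m)}$. In particular, a Tseitin formula on a graph with $m$
vertices and maximum degree $\Delta$ has a tree-like CP refutation of size
$2^\Delta(m\Delta)^{O(\log m)}$ and line space $3$.
\end{theorem}

This is the bound that~\cite{DT20} obtains with unrestricted reuse. The theorem
also covers unsatisfiable random $k$-XOR formulas. For $k = O(\log m)$, our cuts
have coefficients of only $O(\log^4 m)$ bits.

\subparagraph*{Serialization without Reuse}
A \emph{chain proof} for $K$ is a sequence of cuts in which the first is a CG
cut for $K$, each later one is a CG cut for the intersection of $K$ with the
single preceding cut, and the last excludes all of $K$
(Definition~\ref{def:chain}).

\begin{theorem}
\label{thm:enum}
If a compact convex set $K \subseteq \R^n$ has an enumerative branching proof
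$\CT$, then it has a chain proof with at most $2|\CT|-1$ cuts. Suppose further
that $K \subseteq [0,1]^n$ is a polytope given by integer inequalities, and that
all numbers in these inequalities and in $\CT$ have absolute value at most
$W \geq 2$. Then $K$ has an input refutation of size $\poly(n,|\CT|,\log W)$.
\end{theorem}

Thus the serialization of~\cite{DT20} can be freed of all reuse without adding a
single cut. Branching on $0/1$ variables is enumerative, so input CP is complete
and polynomially simulates tree-like resolution.

Galesi, Pudl\'ak and Thapen~\cite{GPT15} showed that one inequality with large
coefficients can record the progress of a lexicographic enumeration. They
obtained CP refutations of constant line space for all unsatisfiable formulas,
of exponential length. A related packing of many constraints into one appears
in~\cite{RMN20}. What we add is a way to advance such an inequality while
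reading it only once.

\subparagraph*{Sketch of Theorem~\ref{thm:enum}}
Suppose that we have derived $s \geq 0$ and want to derive $s \geq 1$, given a
proof for the face $K \cap \set{s=0}$. The lifting step of~\cite{Chv73,DT20}
replaces each cut $q \geq 0$ of that proof by $q + Ms \geq 0$, for a
sufficiently large integer $M$. Verifying a lifted cut calls on $s \geq 0$, and
this is the source of the reuse.

Assume now that on the face each cut $q'$ depends only on the preceding cut $q$.
By duality, $q' + 1 - \lambda q + rs > 0$ holds on all of $K$ for some
$\lambda > 0$ and $r \in \R$. If the two lifting multipliers happen to satisfy
$M' = \lambda M + r$, then
\[
(q' + M's) + 1 > \lambda\,(q + Ms) \quad \text{on } K .
\]
The lifted cut then follows from its predecessor alone, and $s \geq 0$ is not
needed.

The obstacle is that $M'$ has to be an integer. Deep in the tree there is a
whole vector $(M_1,\dots,M_j)$ of multipliers, one for each ancestor, and only
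the scalar $\lambda$ can be adjusted. Here we borrow the other main device
of~\cite{DT20}, which originates with Frank and Tardos~\cite{FT87}: we keep the
multipliers on widely separated scales. A small change of $\lambda$ makes $M'_j$
integral. A far smaller change then makes $M'_{j-1}$ integral while barely
moving $M'_j$, and so on. The remaining errors are absorbed by the strict
inequality above.

\subparagraph*{Tree-Like Size and Branching Depth}
Our last result applies to branching proofs that need not be enumerative.

\begin{theorem}
\label{thm:depth}
Let $\Phi$ be a CNF formula in $n \geq 2$ variables. If $P_\Phi$ has a branching
proof of depth $D \geq 1$, with arbitrary coefficients, then $\Phi$ has an input
CP refutation of size $n^{O(D)}$.
\end{theorem}

Beame et al.\ observed that short tree-like proofs, and short proofs of small
space, give shallow branching proofs. Theorem~\ref{thm:depth} is a converse.

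\begin{corollary}
\label{cor:equiv}
Let $\Phi$ be an unsatisfiable CNF formula in $n \geq 2$ variables with
$P_\Phi \neq \emptyset$. Let $D$ be the least depth of a branching proof for
$P_\Phi$, and let $L$ be the least length of a tree-like CP refutation of
$\Phi$. Then
\[
\Omega(D) \leq \log L \leq O(D \log n).
\]
Moreover, for a family of CNF formulas the following are equivalent.
\begin{enumerate}
\item[(i)] It has input refutations of size $2^{\poly(\log n)}$.
\item[(ii)] It has tree-like refutations of length $2^{\poly(\log n)}$.
\item[(iii)] It has CP refutations of length $2^{\poly(\log n)}$ and line space
$\poly(\log n)$.
\item[(iv)] It has branching proofs of depth $\poly(\log n)$.
\end{enumerate}
No bound on the coefficients is assumed in (ii), (iii) or (iv).
\end{corollary}

\subsection{Conclusions}

Up to quasi-polynomial factors, tree-like CP is exactly as strong as a single
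inequality that is repeatedly updated, and its complexity is governed by
branching depth. Three questions remain. Does input CP simulate tree-like CP
polynomially? Is the factor $\log n$ in Corollary~\ref{cor:equiv} necessary? Our
coefficients for Tseitin formulas are quasi-polynomial in magnitude; do short
tree-like refutations exist with polynomially bounded coefficients?

\subsection{Organization}

Section~\ref{sec:prelims} defines chain proofs and collects the tools from
duality and Diophantine approximation. Section~\ref{sec:serial} contains the
serialization and the proofs of Theorems~\ref{thm:enum} and~\ref{thm:tseitin}.
Section~\ref{sec:depth} proves Theorem~\ref{thm:depth} and
Corollary~\ref{cor:equiv}.

\section{Preliminaries}
\label{sec:prelims}

\subparagraph*{Basic Notation}
For an affine function $u$ on $\R^n$, we write $\norm{u}$ for the largest
absolute value among its $n+1$ coefficients, the constant term included. Thus
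$|u| \leq (n+1)\norm{u}$ on $[0,1]^n$. The notation $y = z\,e^{\pm\delta}$ means
that $y/z \in [e^{-\delta},e^{\delta}]$.

We use Farkas' lemma in the following standard form (see~\cite{Sch86}). Suppose
that a system $g_i \geq 0$ of integer functions with $\norm{g_i} \leq W$, where
$W \geq 2$, has no real solution. Then $\sum_i \mu_i g_i = -d$ for an integer
$d \geq 1$ and integers $0 \leq \mu_i \leq (nW)^{O(n)}$, at most $n+1$ of which
are non-zero.

\subsection{Chain Proofs}

\begin{definition}[Chain Proof]
\label{def:chain}
A \emph{chain proof} of length $L$ for a compact convex set $K$ is a sequence
$U_1,\dots,U_L$ of integer functions such that, with $U_0 := 0$ and
$U_{L+1} := -1$,
\[
K \cap \set{U_t \geq 0} \cap \set{U_{t+1} \leq -1} = \emptyset
\qquad (0 \leq t \leq L).
\]
\end{definition}

The condition says that $U_{t+1} > -1$ on the compact set
$K \cap \set{U_t \geq 0}$. In other words, $U_{t+1} \geq 0$ is a CG cut for that
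set, possibly with a weakened constant term. For $t = L$ it says that the set is
empty.

\begin{lemma}
\label{lem:input}
Let $K \subseteq [0,1]^n$ be a polytope given by integer inequalities
$g_i \geq 0$, and let $U_1,\dots,U_L$ be a chain proof for $K$. Suppose that all
these functions have norm at most $W \geq 2$. Then $K$ has an input refutation
of length $O(nL)$ whose coefficients have $O(n\log(nW))$ bits.
\end{lemma}

\begin{proof}
The line $U_0 \geq 0$ is zero times an axiom. Suppose that $U_t \geq 0$ is the
current line. Farkas' lemma gives
\[
\alpha U_t + \beta(-1-U_{t+1}) + \sum_i \mu_i g_i = -d .
\]
Multiplying the current line by $\alpha$ and adding at most $n+1$ axioms, one at
a time, we obtain $\beta(U_{t+1}+1) - d \geq 0$. If $\beta = 0$, division by $d$
ends the refutation. Otherwise division by $\beta$ gives $U_{t+1} - e \geq 0$,
where $e = \ceil{d/\beta}-1 \geq 0$. We then add $e$ times each of the axioms
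$x_1 \geq 0$ and $1-x_1 \geq 0$, and reach $U_{t+1} \geq 0$.
\end{proof}

\subsection{Farkas Certificates on Slices}

\begin{lemma}
\label{lem:cert}
Let $K$ be compact and convex, and let $\varphi,s_1,\dots,s_j$ be affine
functions with $\varphi > 0$ on $K \cap \set{s_1 = \dots = s_j = 0}$. For every
sufficiently large $B$ there is $\vr \in [-B,B]^j$ with
\begin{equation}
\label{eq:cert}
\varphi + \sum_{i=1}^j r_i s_i \geq 1/B \quad \text{on } K .
\end{equation}
If $K \subseteq [0,1]^n$ is a polytope, and its inequalities, $\varphi$ and the
$s_i$ are integer functions of norm at most $W \geq 2$, then $B = (nW)^{O(n)}$
suffices.
\end{lemma}

\begin{proof}
We may assume $K \neq \emptyset$. The image of $K$ under
$(\varphi,s_1,\dots,s_j)$ is compact and convex, and it misses the ray
$\set{(t,0,\dots,0): t \leq 0}$. Strict separation gives $\beta \geq 0$, $d > 0$
and $\vr$ with $\beta\varphi + \sum_i r_i s_i \geq d$ on $K$. In the polyhedral
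case we obtain the same inequality from Farkas' lemma, applied to the
constraints of $K$ together with $\pm s_i \geq 0$ and $-\varphi \geq 0$. Then
$\beta$, $d$ and the $r_i$ are integers of absolute value $(nW)^{O(n)}$.

If $\beta > 0$, divide by $\beta$. If $\beta = 0$, multiply by
$(1+\max_K|\varphi|)/d$ and add $\varphi$.
\end{proof}

We call a vector $\vr \in [-B,B]^j$ satisfying~\eqref{eq:cert} a
\emph{$B$-certificate} for $\varphi$.

\subsection{Simultaneous Diophantine Approximation}

We need Dirichlet's theorem in the form stated and proved
in~\cite[Section 2.3]{DT20}.

\begin{lemma}
\label{lem:dirichlet}
Let $y \in \R^\nu$ with $\norm{y}_\infty = 1$, and let $N \geq 1$ be an integer.
There is an integer $1 \leq l \leq N^\nu$ such that the vector $p$ obtained by
rounding each coordinate of $ly$ to the nearest integer satisfies
$\norm{ly-p}_\infty < 1/N$ and $\norm{p}_\infty = l$.
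\end{lemma}

We also need an inhomogeneous statement. It is the classical nested interval
argument for rapidly growing frequencies.

\begin{lemma}
\label{lem:round}
Let $G \geq 2$, and let $M_1,\dots,M_j > 0$ satisfy $M_i \geq G M_{i+1}$ for
$i < j$. For all $\lambda,y_1,\dots,y_j \in \R$ there are $\lambda' \in \R$ and
$M'_1,\dots,M'_j \in \Z$ with
\[
|\lambda'-\lambda| \leq 1/M_j \qquad\text{and}\qquad
|M'_i - \lambda' M_i - y_i| \leq 1/G \quad (1 \leq i \leq j).
\]
\end{lemma}

\begin{proof}
Put $\lambda_{j+1} = \lambda$. For $i = j,\dots,1$, let $M'_i$ be an integer
nearest to $\lambda_{i+1}M_i + y_i$, and put $\lambda_i = (M'_i-y_i)/M_i$. Then
$|\lambda_i-\lambda_{i+1}| \leq 1/(2M_i)$. For $\lambda' := \lambda_1$ we get
\[
|\lambda'-\lambda| \leq \frac{1}{2M_j}\sum_{t \geq 0} G^{-t} \leq \frac{1}{M_j},
\qquad
|M'_i - \lambda' M_i - y_i| = M_i|\lambda_i-\lambda_1|
\leq \frac12 \sum_{t \geq 1} G^{-t} \leq \frac1G . \qedhere
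\]
\end{proof}

\section{Serializing Branching Proofs without Reuse}
\label{sec:serial}

We serialize a slightly more general kind of tree, in which a node may change
the scale of its direction in the middle of an enumeration. This freedom is used
only in Section~\ref{sec:depth}.

\begin{definition}[Sweep Tree]
\label{def:sweep}
A \emph{sweep tree} for a compact convex set $K$ is a finite rooted tree. Each
node $v$ has a region $K_v$, which is $K$ at the root, and a list
$q_0,\dots,q_m$ of integer functions, where $m \geq 0$. We require the
following.
\begin{enumerate}
\item The functions $q_0+1$ and $-q_m$ are positive on $K_v$.
\item Each consecutive pair $(q,q')$ of the list is of one of two kinds.
\begin{itemize}
\item A \emph{slice}: $q' = q-1$, and a child with region
$K_v \cap \set{q=0}$ is attached to the pair.
\item A \emph{rescaling} with factor $\kappa \in \set{1/2,2}$: the function
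$q'+1-\kappa q$ is positive on $K_v$.
\end{itemize}
\end{enumerate}
There are no other children. The \emph{length} of the tree is the total number
of entries in all lists.
\end{definition}

The root has depth $0$. A node $v$ of depth $j$ has region
$K \cap \set{s_1 = \dots = s_j = 0}$, where $s_1,\dots,s_j$ are the entries
sliced on the way from the root to $v$. We call these the \emph{path functions}
of $v$.

The tree is \emph{$B$-certified}, for an integer $B \geq 2$, if two conditions
hold. First, every entry has absolute value at most $B$ on $K$. Second, every
function that Definition~\ref{def:sweep} requires to be positive on some $K_v$
has a $B$-certificate with respect to the path functions of $v$. By
Lemma~\ref{lem:cert}, every sweep tree is $B$-certified for some $B$.

\begin{theorem}
\label{thm:sweep}
Let $K$ have a $B$-certified sweep tree of length $L$ and height $h$. Suppose
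that each list has at most $\rho$ rescalings and that all entries have norm at
most $W$. Then $K$ has a chain proof of length $L$ whose functions have norm at
most $W\,\Gamma^{(h+1)^2}$, where $\Gamma := 64LB^2 4^\rho$.
\end{theorem}

The proof occupies the next two subsections. Throughout, we put
\[
\Lambda := 2^\rho, \qquad
N_i := \Gamma^{h+1-i} \quad (1 \leq i \leq h), \qquad
g := \frac{\Gamma}{2\Lambda} = 32LB^2\Lambda .
\]

\subsection{Step 1: The Shape of the Cuts}

Traverse the tree depth first. At each node, read the entries in order, and
traverse the child attached to a slice between the two entries of that slice.
Each entry produces one cut. For an entry $q$ at a node with path functions
$s_1,\dots,s_j$, the cut is
\begin{equation}
\label{eq:line}
U = \sum_{i=1}^j M_i s_i + q ,
\end{equation}
where the $M_i$ are positive integers that will change from one cut to the next.
With $M_{j+1} := 1$, define the \emph{ratios} $R_i := M_i/M_{i+1}$. We will
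maintain the invariant
\begin{equation}
\label{eq:inv}
\frac{N_i}{2\Lambda} \leq R_i \leq 2\Lambda N_i \qquad (1 \leq i \leq j).
\end{equation}
In particular, all ratios are at least $g$.

The first and last cuts are the first and last entries of the root. By condition
1 of Definition~\ref{def:sweep}, Definition~\ref{def:chain} holds for $t=0$ and
$t=L$. It remains to construct, from a cut $U$ satisfying~\eqref{eq:inv}, the
next cut $U'$ and a number $\lambda' > 0$ with
\begin{equation}
\label{eq:goal}
U' + 1 - \lambda' U > 0 \quad \text{on } K .
\end{equation}

Let $j$ now denote the smaller of the depths of the two entries involved. Write
\[
U = \sum_{i=1}^j M_i s_i + w, \qquad U' = \sum_{i=1}^j M'_i s_i + w' .
\]
We first specify the tails $w,w'$, their leading multipliers $c,c'$, a
$B$-certificate $\vr$, and two positive numbers $\lambda,\sigma$. There are
three kinds of moves.

\begin{itemize}
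\item \emph{Descent}, from the entry $s = s_{j+1}$ to the first entry $q$ of the
attached child. Let $\vr$ certify $q+1$. With $N := N_{j+1}$, put
\[
w = s, \quad w' = Ns+q, \quad (c,c') = (1,N), \quad
\lambda = N - r_{j+1}, \quad \sigma = 1 .
\]
\item \emph{Ascent}, from the last entry $q$ of that child to the entry $s-1$.
Let $\vr$ certify $-q$. With $M := M_{j+1} = R_{j+1}$, put
\[
w = Ms+q, \quad w' = s-1, \quad (c,c') = (M,1), \quad
\lambda = \sigma = \frac{1}{M+r_{j+1}} .
\]
\item \emph{Rescaling}, from $q$ to $q'$ with factor $\kappa$. Let $\vr$ certify
$q'+1-\kappa q$, and put
\[
w = q, \quad w' = q', \quad (c,c') = (1,1), \quad
\lambda = \kappa, \quad \sigma = 1 .
\]
\end{itemize}

Since $N,M \geq g \geq 2B$, we have $\lambda > 0$ and $0 < \sigma \leq 1$. The
function $w'+1-\lambda w$ equals $q+1+r_{j+1}s$ in a descent, and it equals
$\sigma(-q+r_{j+1}s)$ in an ascent. Hence in all three cases
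\begin{equation}
\label{eq:tail}
w' + 1 - \lambda w + \sigma\sum_{i=1}^j r_i s_i \geq \frac{\sigma}{B}
\qquad\text{and}\qquad |w| \leq 2cB \qquad \text{on } K .
\end{equation}
If $j=0$, this is already~\eqref{eq:goal} with $\lambda' = \lambda$, and the
only ratio that $U'$ can have is $R'_1 = N_1$. So assume $j \geq 1$.

\subsection{Step 2: Rounding the Multipliers}

Put $G := N_j/(2\Lambda) \geq g$. By~\eqref{eq:inv}, we have $M_i \geq GM_{i+1}$
for $i<j$, and $M_j = cR_j \geq cG$. Apply Lemma~\ref{lem:round} with
$y_i = \sigma r_i$. It returns $\lambda'$ and integers $M'_1,\dots,M'_j$ such
that
\begin{equation}
\label{eq:round}
|\lambda'-\lambda| \leq \frac{1}{M_j} \leq \frac{1}{cG}, \qquad
M'_i = \lambda' M_i + \sigma r_i + \varepsilon_i, \qquad
|\varepsilon_i| \leq \frac1G .
\end{equation}
This defines $U'$. It is an integer function of the form~\eqref{eq:line}.

\subparagraph*{The cut is valid}
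By~\eqref{eq:round},
\[
U' + 1 - \lambda' U
= \Big(w'+1-\lambda w + \sigma\sum_{i=1}^j r_i s_i\Big)
+ \sum_{i=1}^j \varepsilon_i s_i + (\lambda-\lambda')w .
\]
By~\eqref{eq:tail}, on $K$ this is at least
$\sigma/B - (j+2)B/G \geq \sigma/B - 2LB/G$. So~\eqref{eq:goal} follows once
$\sigma G > 2LB^2$. When $\sigma = 1$ this holds because $G \geq g$. In an
ascent, \eqref{eq:inv} gives $1/\sigma \leq 2M \leq 4\Lambda N_{j+1}$, and
therefore
\[
\sigma G \geq \frac{N_j}{8\Lambda^2 N_{j+1}} = \frac{\Gamma}{8\Lambda^2}
= 8LB^2 .
\]

\subparagraph*{The scales stay separated}
Put $\kappa := 1$ for descents and ascents. We use
$|\ln(1+z)| \leq 2|z|$ for $|z| \leq 1/2$. The quantity $\lambda c/c'$ equals
$(N-r_{j+1})/N$, $M/(M+r_{j+1})$ or $\kappa$ in the three cases, so
\begin{equation}
\label{eq:drift1}
\lambda c/c' = \kappa\, e^{\pm 2B/g} .
\end{equation}
In particular $\lambda c \geq 1/4$, and thus $\lambda M_j \geq g/4$. It follows
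that $|\lambda'-\lambda| \leq 4\lambda/g < \lambda$, so $\lambda' > 0$ as
required. Next, by~\eqref{eq:round},
\[
|M'_i - \lambda M_i| \leq \frac{M_i}{M_j} + B + 1
\leq 2B\,\frac{M_i}{M_j} \leq \frac{8B}{g}\,\lambda M_i .
\]
Hence $M'_i = \lambda M_i\, e^{\pm 16B/g}$, and in particular $M'_i > 0$.
Combining this with~\eqref{eq:drift1} and $32B/g \leq 1/(2L)$, the new ratios
satisfy
\begin{equation}
\label{eq:drift2}
R'_i = R_i\, e^{\pm 1/(2L)} \quad (i<j), \qquad
R'_j = M'_j/c' = \kappa R_j\, e^{\pm 1/(2L)} .
\end{equation}

The ratio $R_i$ is created with value $N_i$ when the traversal descends to a
node $v$ of depth $i$. It is discarded when the traversal ascends from $v$. In
between, it picks up a factor $\kappa \neq 1$ only at the rescalings in the list
of $v$, and any product of these factors lies in $[1/\Lambda,\Lambda]$. There
are fewer than $L$ moves, so the remaining factors in~\eqref{eq:drift2} multiply
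to $e^{\pm 1/2} \in [1/2,2]$. This proves~\eqref{eq:inv} for $U'$ and completes
the induction.

Finally, every multiplier is at most
$\prod_{i=1}^h 2\Lambda N_i \leq \Gamma^{h(h+3)/2}$. A cut has at most
$h+1 \leq \Gamma$ terms, so its norm is at most $W\Gamma^{(h+1)^2}$. This proves
Theorem~\ref{thm:sweep}. \qed

\subsection{Proof of Theorem~\ref{thm:enum}}
\label{subsec:enum}

We turn $\CT$ into a sweep tree with the same nodes and regions. A leaf with
empty region receives the list consisting of the zero function. A node with
direction $\va$, bounds $l \leq u$ and $m = \floor{u}-\ceil{l}+1$ children
receives the list
\[
q_i := \floor{u} - i - \va\vx \qquad (0 \leq i \leq m),
\]
in which every pair is a slice. On its region we have
$q_0 \geq \floor{u}-u > -1$ and $q_m \leq \ceil{l}-1-l < 0$. Each list has one
more entry than its node has children, so the length is $2|\CT|-1$.
Theorem~\ref{thm:sweep}, with $\rho=0$, gives the chain proof.

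In the polyhedral case, Lemma~\ref{lem:cert} allows $B = (nW)^{O(n)}$. As
$h < |\CT|$, the cuts have $\poly(n,|\CT|,\log W)$ bits, and
Lemma~\ref{lem:input} gives the input refutation. \qed

\subsection{Upper Bounds for Tseitin Formulas}

\begin{proof}[Proof of Theorem~\ref{thm:tseitin}]
We use a version of the binary search of Beame et al.~\cite{BFI18} and Fleming
et al.~\cite{FGI21}, and record its certificates. We may assume that every
variable occurs in an equation, so $n \leq km$.

Write the equations as $\ell_i(\vx) \equiv b_i \pmod 2$, where $\ell_i$ is a sum
of at most $k$ distinct variables. For a set $J$ of equations, put
$\ell_J = \sum_{i \in J}\ell_i$ and $b_J = \sum_{i \in J} b_i$. Since the system
is unsatisfiable, there is a set $I$ such that $b_I$ is odd and $\ell_I = 2z$
for a linear form $z$ with integer coefficients. The forms $z$ and $\ell_J$ take
values in $[0,km]$ on the cube.

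Say that a node \emph{convicts} $J$ if, for some integer
$c \not\equiv b_J \pmod 2$, the function $\ell_J - c$ is a linear combination of
its path functions with coefficients in $[-2,2]$. We build an enumerative proof
as follows.
\begin{itemize}
\item The root enumerates $z \in \set{0,\dots,km}$. Each child convicts $I$.
\item A node that convicts $J$ with value $c$, where $|J| \geq 2$, splits $J$
into nearly equal parts $J_1,J_2$ and enumerates
$\ell_{J_1} \in \set{0,\dots,km}$. The child with value $c_1$ convicts $J_1$ if
$c_1 \not\equiv b_{J_1}$. Otherwise it convicts $J_2$, with value $c-c_1$.
\item Below a node that convicts $\set{i}$ with value $c$, we enumerate the
variables of $\ell_i$ over $\set{0,1}$, one after another.
\end{itemize}

Consider a leaf, and let $c^*$ be the value of $\ell_i$ under the assignment
chosen in the last stage. If $c^* = c$, the assignment violates equation $i$ and
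falsifies a clause. Each literal of this clause is a path function up to sign,
so a signed sum of path functions is at least $1$ on $P_\Phi$. If $c^* \neq c$,
subtract the expressions for $\ell_i-c$ and $\ell_i-c^*$. They involve different
path functions, so we get a combination with coefficients in $[-2,2]$ that is
identically $|c-c^*| \geq 1$. In both cases the region of the leaf is empty, and
the zero function has a $2$-certificate there.

Convert the proof into a sweep tree as in Section~\ref{subsec:enum}. At internal
nodes, $q_0+1$ and the negative of the last entry are at least $1$ on the whole
cube. The tree is therefore $B$-certified for $B = km+1$, and its entries have
norm at most $km$. Its height and length satisfy
\[
h \leq \ceil{\log_2 m}+1+k, \qquad L \leq 2^k(km)^{O(\log m)} .
\]
Theorem~\ref{thm:sweep} gives a chain proof of length $L$ whose coefficients
have $O(h^2\log(LB))$ bits. This is $O(\log^4 m)$ when $k = O(\log m)$.
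Lemma~\ref{lem:input} turns the chain into an input refutation of size
$L \cdot \poly(k,m)$. A Tseitin formula is the special case with one equation
per vertex and $k = \Delta$.
\end{proof}

\section{Simulating Shallow Branching Proofs}
\label{sec:depth}

We replace each disjunction of a branching proof by a piece of a sweep tree with
polynomially many exits. Each exit must lie on one side of the disjunction as a
set of \emph{real} points, so that empty leaves stay empty. Throughout this
section,
\[
\nu := n+1, \qquad Q := (2\nu)^\nu, \qquad W := (\nu+2)Q .
\]

\subsection{Step 1: Reducing the Coefficients}

The following lemma is a simplified form of the substitution sequences
of~\cite{DT20}, which rest on the decomposition of Frank and
Tardos~\cite{FT87}. We can afford to duplicate subtrees, so no repair of the
leaves will be necessary.

\begin{lemma}
\label{lem:ft}
For every integer function $\varphi$ there are integer functions
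$p_1,\dots,p_k$ of norm at most $W$, with $k \leq n+2$, such that the following
holds for all $i \leq k$ and all $\vx \in [0,1]^n$ with
$p_1(\vx) = \dots = p_{i-1}(\vx) = 0$:
\[
p_i(\vx) \geq 1 \Rightarrow \varphi(\vx) \geq 1, \qquad
p_i(\vx) \leq -1 \Rightarrow \varphi(\vx) \leq -1 .
\]
For $i=k$ we moreover have $\varphi(\vx) = p_k(\vx)$.
\end{lemma}

\begin{proof}
Identify affine functions with vectors in $\R^\nu$, and put
$\varphi_1 = \varphi$. As long as $\norm{\varphi_i} \geq 2Q$, apply
Lemma~\ref{lem:dirichlet} to $\varphi_i/\norm{\varphi_i}$ with $N = 2\nu$,
obtaining $l$ and $p_i$. Put
\[
\alpha_i := \norm{\varphi_i}/l \geq 2, \qquad
\varphi_{i+1} := \varphi_i - \alpha_i p_i .
\]
Then $\norm{p_i} \leq Q$ and $\norm{\varphi_{i+1}} \leq \alpha_i/(2\nu)$. Zero
coordinates of $\varphi_i$ remain zero in $\varphi_{i+1}$, and a coordinate of
largest absolute value becomes zero. The process therefore stops at an index
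$k \leq \nu+1$. Put
\[
p_k := \varphi - \sum_{i<k}\floor{\alpha_i}\,p_i
= \varphi_k + \sum_{i<k}(\alpha_i-\floor{\alpha_i})\,p_i .
\]
The first expression shows that $p_k$ is an integer function that agrees with
$\varphi$ where $p_1,\dots,p_{k-1}$ vanish. The second shows that
$\norm{p_k} \leq W$.

Now let $i<k$. At a point of the cube where $p_1,\dots,p_{i-1}$ vanish, we have
$\varphi = \alpha_i p_i + \varphi_{i+1}$ and $|\varphi_{i+1}| \leq \alpha_i/2$.
Both implications follow from $\alpha_i \geq 2$.
\end{proof}

\subsection{Step 2: Sweeping across a Hyperplane}

A function of norm $W$ takes too many values to be enumerated. We instead
approach its zero set at finer and finer scales, cross it, and leave at coarser
and coarser scales. This use of bit scaling is modelled on the CG rank bounds
of~\cite{BEHS99,ES03} and on the threshold circuits of~\cite{BW06}.

\begin{lemma}
\label{lem:scale}
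Let $p$ be an integer function with $\norm{p} \leq W$, and let
$J := \ceil{\log_2 W}$. There is a list of $O(nJ)$ integer functions of norm
$O(W)$, with $2J$ rescalings, that has the following properties.
\begin{enumerate}
\item Every function that Definition~\ref{def:sweep} requires to be positive is
at least $1$ on $[0,1]^n$.
\item One slice, the \emph{central} slice, is $(p,p-1)$. For every other slice
$(q,q-1)$, the set $[0,1]^n \cap \set{q=0}$ is contained in $\set{p \leq -1}$ or
in $\set{p \geq 1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p^{(i)}$ be obtained from $p/2^i$ by rounding every coefficient up. Thus
$p^{(0)} = p$, and $|p^{(J)}| \leq \nu$ on the cube. Comparing coefficients
shows that on the cube
\begin{equation}
\label{eq:scale}
p^{(i)} \leq 2p^{(i+1)} \leq p^{(i)} + \nu, \qquad
2^i(p^{(i)}-\nu) \leq p \leq 2^i p^{(i)} .
\end{equation}
The list is the concatenation of the following blocks:
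\begin{align*}
& p^{(i)}+\nu,\ \ p^{(i)}+\nu-1,\ \dots,\ p^{(i)}
&& \text{for } i = J,J-1,\dots,1, \\
& p+\nu,\ \dots,\ p,\ \ p-1,\ \dots,\ p-(2\nu+2), \\
& p^{(i)}-(\nu+1),\ \dots,\ p^{(i)}-(2\nu+2)
&& \text{for } i = 1,2,\dots,J .
\end{align*}
Pairs inside a block are slices. Pairs between blocks are rescalings, with
factor $2$ before the middle block and with factor $1/2$ after it.

On the cube, the first entry is non-negative and the last is at most $-1$. The
rescalings satisfy property 1 because, by~\eqref{eq:scale},
\[
p^{(i-1)}+\nu \geq 2p^{(i)}, \qquad
p^{(i+1)}-(\nu+1) \geq \tfrac12\big(p^{(i)}-(2\nu+2)\big) .
\]
On a slice before the middle block we have $p^{(i)} \leq -1$, hence
$p \leq -1$. On a slice after it we have $p^{(i)} \geq \nu+1$, hence $p \geq 1$.
A slice in the middle block fixes $p$ to an integer, which is zero only for the
central slice.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:depth}}

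For each node $y$ of the branching proof, and each starting region contained in
the region of $y$, we build a sweep tree by recursion. If $y$ is a leaf, the
starting region is empty, and we use one node whose list consists of the zero
function.

Otherwise $y$ branches on $\varphi \leq 0$ or $\varphi \geq 1$. Take
$p_1,\dots,p_k$ from Lemma~\ref{lem:ft}. Create nodes $v_1,\dots,v_k$, where
$v_1$ has the starting region and $v_i$ carries the list of
Lemma~\ref{lem:scale} for $p_i$. For $i<k$, attach $v_{i+1}$ to the central
slice of $v_i$. Call all other slices of these nodes \emph{exits}.

The functions $p_1,\dots,p_{i-1}$ vanish on the region of $v_i$. By the two
lemmas, the region of each exit is therefore contained in $\set{\varphi \leq 0}$
or in $\set{\varphi \geq 1}$. This includes the central slice of $v_k$, on which
$\varphi = 0$. To each exit we attach the sweep tree built for the corresponding
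child of $y$.

Since $J = O(n\log n)$, one disjunction produces $O(n^3\log n)$ entries and
exits. The whole sweep tree thus has
\[
L = n^{O(D)}, \qquad h \leq (n+2)D, \qquad \rho = O(n\log n).
\]
At internal nodes the zero vector serves as a certificate. At the leaves
Lemma~\ref{lem:cert} applies, so the tree is $B$-certified with
$B = (nW)^{O(n)}$. Theorem~\ref{thm:sweep} gives a chain proof of length
$n^{O(D)}$ with coefficients of $\poly(n,D)$ bits, and Lemma~\ref{lem:input}
completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:equiv}}

We recall the two balancing arguments; compare~\cite{IPU94,BFI18}. To
\emph{query} a line $u \geq 0$ is to branch on $u \geq 0$ or $u \leq -1$. We call
the line true on the first side and false on the second. Under either rule, a
real point that satisfies the premises has $u > -1$ for the conclusion
$u \geq 0$. Hence a region is empty as soon as a false line is an axiom, is also
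true, or has only true premises. The final line $-1 \geq 0$ is false everywhere.

Consider a tree-like refutation of length $L$. We maintain a connected part
$\CS$ of the proof tree whose top line is false, and such that all premises of
its lines that lie outside $\CS$ are true. Initially $\CS$ is the whole tree. If
$|\CS| \geq 2$, some edge splits $\CS$ into two parts of size at most
$(2|\CS|+1)/3$ each. We query the premise on that edge. If it is false we keep
the part that derives it, and otherwise we keep the other part. When $|\CS|=1$
the region is empty. This gives a branching proof of depth $O(\log L)$.

Now consider a refutation of length $L$ and line space $s$, viewed as a sequence
of memory states with one new line per state. We maintain two states such that
all lines of the earlier one are true and some line of the later one is false.
Querying all lines of the middle state halves the distance between them. When
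the two states are consecutive, the region is empty. This gives depth
$O(s\log L)$.

The first argument shows that $\log L = \Omega(D)$, and Theorem~\ref{thm:depth}
shows that $\log L = O(D\log n)$. For the equivalences, (i) implies both (ii)
and (iii) by definition. Each of these implies (iv) by the arguments above, and
(iv) implies (i) by Theorem~\ref{thm:depth}. \qed

\end{document}
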